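# From Newton's equations with vanishing noise to the Boltzmann equation without cutoff

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider particles that repel each other through an inverse power law, in the Boltzmann–Grad scaling, and feel a white-noise force whose amplitude vanishes as a power of the collision scale. We prove propagation of chaos in $L^1$ towards the spatially inhomogeneous Boltzmann equation without angular cutoff, for as long as this equation has a regular solution. All power laws, from hard to very soft, are covered if the potential is screened at a distance polynomially larger than the collision scale. For steep enough power laws no screening is needed. The main tool is a bound on correlation functions that does not deteriorate with time. It comes from showing that any finite group of particles has frequent periods of free flight.

## 1. Introduction

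### 1.1. Background

A dilute gas on the torus $\mathbb T^3$ is described by a density $f_t(x,v)$ solving
$$\partial_tf+v\cdot\nabla_xf=Q(f,f),\qquad Q(f,f)=\int_{\mathbb R^3}\int_{\xi^\perp}(f'f'_*-ff_*)\,|\xi|\,db\,dv_*. \tag{1.1}$$
Here $\xi=v-v_*$, and $(v',v_*')$ are the outgoing velocities of two particles that approach with velocities $(v,v_*)$ and impact parameter $b$. We take the potential $\Phi(y)=|y|^{-p}$ with $p>1$. The relative position solves $\ddot y=-2\nabla\Phi(y)$, and $\xi$ is rotated by an angle $\theta$. In terms of the outgoing direction $\sigma$, one has the classical formulas [19]
$$|\xi|\,db=|\xi|^\gamma\,\mathsf b(\cos\theta)\,d\sigma,\qquad \mathsf b(\cos\theta)\approx\theta^{-2-2s},\qquad s=1/p,\qquad\gamma=1-4s\in(-3,1).\tag{1.2}$$
The total cross-section is infinite, so the integral in $b$ is taken over circles first.

Kac [12] proposed to justify the product $ff_*$ from a random process without positions, in which pairs collide at prescribed rates. Tabary [18] recently completed this program by treating the very soft potentials $p\le4/3$. Kac's process stands in for a mechanical system, where positions decide who collides and the collision rates have to be derived. For the kernels (1.2), we know of no derivation of the nonlinear equation from such a system, even for short times. This paper gives one, in the presence of a vanishing noise.

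### 1.2. Main results

#### 1.2.1. Propagation of chaos for all power laws

Fix $\delta,a>0$ and set
$$\varepsilon=N^{-1/2},\qquad R=\varepsilon^{-\delta},\qquad\kappa=\varepsilon^a,\qquad \Phi_R(y)=|y|^{-p}\chi(|y|/R),$$
where $\chi(t)=(1-(2t-1)_+^4)_+^4$. Thus $\Phi_R=\Phi$ for $|y|\le R/2$ and $\Phi_R=0$ for $|y|\ge R$. The states $z_i=(x_i,v_i)\in\mathbb T^3\times\mathbb R^3$, $i\le N$, solve
$$dx_i=v_i\,dt,\qquad dv_i=-\frac1\varepsilon\sum_{j\ne i}\nabla\Phi_R\Big(\frac{x_{ij}}\varepsilon\Big)dt+\sqrt2\,\kappa\,dB_i. \tag{1.3}$$
Here $x_{ij}$ is the shortest representative of $x_i-x_j$, and the $B_i$ are independent Brownian motions. The energy is a Lyapunov function, so (1.3) is globally well posed. We write $F^{N:j}_t$ for the law of $(z_1,\dots,z_j)(t)$.

A *regular solution* of (1.1) on $[0,T_*]$ is a probability density $f$ with bounded continuous derivatives up to order three and a uniform Gaussian upper bound. By interpolation, there is then $\beta>0$ such that $f$ and its derivatives up to order two are $O(e^{-2\beta|v|^2})$.

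We assume that the initial law is symmetric and that, for some constant $A$,
$$|x_{ij}|\ge\varepsilon\ \text{ for all }i\neq j,\qquad F_0^{N:k}\le(1+A\varepsilon)^kf_0^{\otimes k}\ \text{ for all }k.\tag{1.4}$$
This holds for $f_0^{\otimes N}$ conditioned on the first property, since each added particle changes the partition function by a factor $1-O(N\varepsilon^3)$.

**Theorem 1.1.** *There is an absolute constant $\delta_0>0$ with the following property. For all $p>1$ and $0<\delta\le\delta_0$ there is $a_0>0$ such that, if $0<a\le a_0$, $f$ is a regular solution on $[0,T_*]$ and (1.4) holds, then for every $T<T_*$ and $j\ge1$,*
$$\sup_{t\le T}\big\|F^{N:j}_t-f_t^{\otimes j}\big\|_{L^1}\le C_j\,\kappa ,$$
*with $C_j$ independent of $N$.*

#### 1.2.2. Potentials of infinite range

**Theorem 1.2.** *Let $p\ge p_0:=6/\delta_0$. Replace the pair force in (1.3) by the unscreened force $-\varepsilon^{-1}\sum_{n\in\mathbb Z^3}\nabla\Phi((x_{ij}+n)/\varepsilon)$. Then the conclusion of Theorem 1.1 holds for all sufficiently small $a>0$.*

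**Remark 1.3.** Over the whole time interval, the direct contribution of the noise to a velocity is $O(\kappa)$. The noise does not choose collision partners and leaves no trace in the limit. It is nevertheless essential to our proof, and the case $\kappa=0$ remains open. The constants $\delta_0,a_0$ are small and $p_0$ is very large; we have not optimized them. Some screening is necessary for general data when $p\le2$, because the mean-field force has size $N\varepsilon^p$.

**Remark 1.4.** There is no smallness condition on $T$ or on $f$. Regular solutions exist globally near Maxwellians for every $p>1$ [9]. The case $j=2$ of the theorems gives convergence in probability of the empirical measure $\mu_t=\frac1N\sum_i\delta_{z_i(t)}$ to $f_t$.

### 1.3. Related literature and proof strategy

**Kac's program.** For soft potentials, propagation of chaos is due to Fournier and Mischler [7] and Tabary [18]. Both use the monotonicity of the Fisher information proved by Imbert, Silvestre and Villani [11]. Liu, Xu and Zhang [14] obtained a rate for $\gamma\in(-1,0)$. All these results are spatially homogeneous and postulate the collision rates.

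**Newtonian dynamics.** Lanford [13] derived the hard-sphere equation for short times. His theorem was extended to short-range potentials, see [8]. Deng, Hani and Ma [4] reached the whole lifespan of a regular solution for hard spheres.

For long-range forces, the derivations known to us concern linear equations. Ayi [2] treats a tagged particle near equilibrium, with potentials decaying much faster than any exponential. Desvillettes and Pulvirenti [5] treat the Lorentz gas with power laws, screened much as in Theorem 1.1. The obstacle is that each particle has polynomially many encounters per unit time, so expansions in collision histories converge only for a vanishing time.

**Dynamics with noise.** Olla, Varadhan and Yau [16] added a weak noise to a Hamiltonian system in order to derive the Euler equations. Our model follows their example.

**Strategy of proof.** We follow a mollified empirical density, as in Oelschläger's theory of moderate interactions [15], and stop as soon as it leaves a neighbourhood of $f$. There are three main steps.

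1. A monotone functional of Morawetz type, in the spirit of the dispersion estimates of [10], bounds the impulse exchanged inside a small cluster. Combined with the noise, this shows that any finite group of particles was recently in free flight.
2. During that flight the noise spreads the particles over a mesoscopic cell. Their correlation functions are then controlled by the mollified density. This renews Lanford's a priori bound at every time.
3. Over a short step, collisions are binary up to a small error, and they produce the Boltzmann operator. A maximum principle shows that the mollified density stays close to $f$.

The tree estimate in Lemma 2.1 is classical; compare [3, 13]. The treatment of $Q$ in Section 3 uses the changes of variables of [1] and the point of view of Silvestre [17].

### 1.4. Notation and layout

For an absolute constant $\alpha\le1/100$, set
$$L=\log\tfrac1\varepsilon,\quad V=L^{3/4},\quad\ell=R\varepsilon,\quad\tau=1/\lceil\varepsilon^{-\alpha}\rceil,\quad h=\tau^{30},\quad t_n=nh,\quad\bar t_n=t_n+h^2.$$
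We write $h^{-O(1)}$ for a power with an absolute exponent, and $\mathfrak n$ for any quantity bounded by $\varepsilon^{1/50}h^{-O(1)}$. Finitely many such exponents occur, and none depends on $\alpha$. We fix $\alpha$ so small that $\mathfrak n\le h^2$ in every case.

We take $\delta_0=\alpha/10$ and $a_0\le\alpha/10$. Then, for small $\varepsilon$,
$$R^4L^C\le\tau^{-1/2},\qquad\kappa\ge\tau^{1/8}.\tag{1.5}$$
Constants $C,c$ may depend on all fixed data, including the size of a finite group of particles, but not on $\varepsilon$. A quantity is *very small* if it is at most $\exp(-\varepsilon^{-c})$. Very small events are discarded without comment.

*Free motion* means (1.3) without forces. Its semigroup on densities is $P_t$, with kernel $G_t(z|z_0)$ and adjoint $P^*_t$. Both semigroups contract $L^1$ and $L^\infty$. With $\rho(v)=\langle v\rangle^{-7}$, the Gaussian formula for $G_t$ gives
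$$P_t\rho\le C\rho,\qquad G_t\le C\kappa^{-6}t^{-6}\ \ (t\le1),\qquad\|P_tg\|_{L^\infty_xC^\nu_v}\le C(\kappa^2t)^{-\nu/2}\|g\|_\infty.\tag{1.6}$$
For $t\ge h^2$, the kernel and its derivatives up to order three are at most $h^{-O(1)}$. The norm $\|\phi\|_{\rm Lip}$ includes the supremum norm.

Section 2 treats finitely many particles, Section 3 is deterministic, and Section 4 proves the theorems. Two technical lemmas are proved in the appendices.

## 2. Estimates for a few particles

### 2.1. Clusters

Two particles *meet* when their distance is at most $\ell$. A set $S$ of particles is *isolated* if it feels no force from the others. Its energy
$$H_S=\sum_{i\in S}|v_i|^2+2\sum_{i<j\in S}\Phi_R(x_{ij}/\varepsilon)$$
then satisfies
$$dH_S=6\kappa^2|S|\,dt+2\sqrt2\,\kappa\sum_{i\in S}v_i\cdot dB_i.\tag{2.1}$$

Given a time interval, the *free path* $\tilde z_i$ is the free motion started from $z_i$ at the left endpoint and driven by $B_i$. Two particles are *linked* if their real paths meet or their free paths meet. The connected components of this graph are the *clusters* of the interval. Each cluster is isolated.

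We shall use the following hitting estimate. Suppose a relative position moves with speed at most $CL$ and has density at most $D$ at all times. If it enters the ball of radius $\ell$, it stays in the ball of radius $2\ell$ for a time $c\ell/L$. Hence
$$\mathbb P(\text{meeting during }J)\le CD\,\ell^2(L|J|+\ell).\tag{2.2}$$

**Lemma 2.1.** *Let $S=S_0\sqcup S_1$ be an isolated system on $[0,t]$, with $S_0\ne\emptyset$, and put $\Lambda_t=L^4\ell^2(t+\ell)$.*

*(i) Fix the Brownian paths and the initial states of $S_0$. Consider the initial states of $S_1$ for which, by some time $t'\le t$, every particle is connected to $S_0$, all real and free speeds having stayed below $L$. They form a set of measure at most $C\Lambda_t^{|S_1|}$.*

*(ii) Let $\mathcal C$ be the event that all speeds stay below $L$ and every particle is connected to $S_0$ by real meetings. Then for $\Gamma\ge0$,*
$$\int\mathbb E\big[1_{\mathcal C}\,\Gamma(z_{S_0}(t))\big]\,dz_S(0)\le C\Lambda_t^{|S_1|}\int_{|v_i|\le L}\Gamma .$$

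*Proof.* Start from the block $S_0$ and the singletons of $S_1$. Merge two blocks whenever a link appears between them, breaking ties arbitrarily. Each block is isolated until it merges.

Fix the initial velocities, and fix one of the boundedly many merging histories: the successive pairs $(i_l,j_l)$ and the types of their links. The initial differences $y_l=x_{i_l}-x_{j_l}$ are volume-preserving coordinates for the positions of $S_1$. Given $y_1,\dots,y_{l-1}$, the motions of the two blocks merged at step $l$ are known up to their relative translation $y_l$. The link confines $y_l$ to the $\ell$-neighbourhood of a curve of length at most $2Lt$. Integrating in reverse order, and then over the velocities, gives (i).

Lebesgue measure is invariant for an isolated system, and the adjoint generator is obtained by reversing the velocities. So (ii) follows from the same argument for the time-reversed process, using real links only. ∎

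### 2.2. Deflection angles

Let $\theta_R$ be the deflection angle for $\Phi_R$, and let $Q_R$ be the corresponding operator (1.1). Only $|b|\le R$ contributes to $Q_R$. Put $\bar\theta=\min(1,|\xi|^{-2}|b|^{-p})$.

**Lemma 2.2.** *We have $\theta+\theta_R\le C\bar\theta$ and $|\theta_R-\theta|\le CR^{-p}|\xi|^{-2}$.*

*Proof.* Let $Y$ be a scattering trajectory for $\Phi_R$, with closest approach $r_0\ge|b|$ at time $0$. We have $|\xi|^2=|\dot Y|^2+4\Phi_R(Y)$ and $r|\Phi_R'|\ge\Phi_R$. Therefore $\frac{d^2}{dt^2}|Y|^2\ge|\xi|^2$, and
$$|Y(t)|^2\ge r_0^2+\tfrac12|\xi|^2t^2.\tag{2.3}$$
The total impulse is thus at most $C|b|^{-p}/|\xi|$. The same holds for $\Phi$, which proves the first bound.

For the second, recall that
$$\theta=\pi-2\int_{r_0}^\infty|b|\,r^{-2}\big(1-|b|^2r^{-2}-4|\xi|^{-2}\Phi(r)\big)^{-1/2}dr.$$
Suppose the turning point for $\Phi$ is at most $R/4$. Then it is also the turning point for $\Phi_R$. The two integrands differ only on $r\ge R/2$, where the radicands are at least $1/2$, and the bound follows. Otherwise $|b|\ge R/8$ or $|\xi|^{-2}\ge cR^p$, and the first bound suffices. ∎

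### 2.3. One collision in the presence of noise

The next lemma is proved in Appendix A.

**Lemma 2.3.** *Let $Y$ be a scattering trajectory for $\Phi_R$ with $\varepsilon^{1/100}\le|\xi|\le CL$ and $|b|\le R$. Let $y=Y+e_0+e$ solve $\ddot y=-2\nabla\Phi_R(y)+\ddot e_0$. Assume that $|e_0|+|\dot e_0|\le\varepsilon^{1/10}$, and that $e=\dot e=0$ when $Y$ enters $\{|y|\le2R\}$. Then $|y-Y|+|\dot y-\dot Y|\le\varepsilon^{1/20}$ until $Y$ leaves this ball.*

**Proposition 2.4.** *Let $h/2\le t\le h$. Let $g_1,g_2\ge0$ satisfy $g_i+|\nabla g_i|\le h^{-O(1)}$ and have very small mass in $\{|v|>3L\}$. Start an isolated pair from the measure $g_1\otimes g_2$.*

*Outside an event of measure $O(\varepsilon^2\mathfrak n)$, which contains the pairs meeting at time $0$, one of two things happens. Either there is no meeting, or all real and free meetings occur within $2\varepsilon^{3/4}$ of one time $t^*$.*

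*Moreover, put $g_{i,r}=P_rg_i$ and $\phi_r=P^*_{t-r}\phi$. For any interval $J\subset[0,t]$,*
$$\begin{aligned}\mathbb E\big[1_{t^*\in J}\,(\phi(z_1(t))+\phi(z_2(t)))\big]={}&\varepsilon^2\int_J\!\int_{|b|\le R} g_{1,r}(x,v)\,g_{2,r}(x,v_*)\,\big(\phi_r(x,v')+\phi_r(x,v_*')\big)\,|\xi|\,db\,dv_*\,dv\,dx\,dr\\&+O(\varepsilon^2\mathfrak n\|\phi\|_{\rm Lip}),\end{aligned}$$
*where $v',v_*'$ are computed with $\Phi_R$. The same formula holds for the free paths, with $(v,v_*)$ in place of $(v',v_*')$.*

*Proof.* Pairs meeting at time $0$ have measure at most $\ell^3h^{-O(1)}$. Cut $[0,t]$ into intervals of length $\vartheta\in[\varepsilon^{3/4},2\varepsilon^{3/4}]$. Up to very small events, the noise acting during one interval changes positions by less than $\frac12\varepsilon^{11/10}$ and velocities by less than $\varepsilon^{1/3}$.

At a left endpoint $r$, write the state of the free pair as $(x,v)$, $(x-\varepsilon b+\varsigma\xi,v_*)$, with $b\perp\xi$. Lebesgue measure becomes $\varepsilon^2|\xi|\,db\,d\varsigma\,dv_*\,dv\,dx$. Call the state *clean* if
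$$|\xi|\ge\varepsilon^{1/100},\qquad|b|\le R-\varepsilon^{1/10},\qquad\varepsilon^{9/10}\le\varsigma\le\vartheta-\varepsilon^{9/10},$$
and in that case set $t^*=r+\varsigma$.

A clean state produces a meeting during the interval. The states which are not clean but can produce one have measure $O(\varepsilon^2\vartheta\,\mathfrak n)$. Summing over the intervals, we may assume that the first meeting comes from a clean state.

Apply Lemma 2.3, with lengths and times divided by $\varepsilon$. At time $r+\vartheta$ the two real states lie within $C\varepsilon^{1/20}$ of $(x,v')$ and $(x,v_*')$. The particles are then moving apart with relative speed at least $\frac12\varepsilon^{1/100}$. The noise cannot reverse this motion within a time $\varepsilon^{1/20}$. After that time the relative position under free motion has density at most $C\kappa^{-3}\varepsilon^{-9/40}$. By (2.2), a further meeting has conditional probability at most $\varepsilon$. The same holds for the free pair.

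We also need that a clean state is rarely preceded by a meeting. The law of the free paths is bounded by $h^{-O(1)}$ times the stationary Lebesgue path measure. Reversing time in the preceding argument shows that such events have total measure $O(\varepsilon^2\mathfrak n)$.

The expectation is therefore, up to the stated error, a sum over $r$ of integrals over all clean states. By the Markov property, the integrand is
$$g_{1,r}\,g_{2,r}\,\big(\phi_{r+\vartheta}(x,v')+\phi_{r+\vartheta}(x,v_*')\big)$$
up to the same error. Finally, shift the arguments to position $x$ and time $r+\varsigma$, and add back the states that are not clean. Each operation costs $O(\varepsilon^2\mathfrak n\|\phi\|_{\rm Lip})$. ∎

## 3. Stability of the limit equation

### 3.1. Removing the screening

Let $F$ be an even function on $\mathbb R^3$. Let $\bar F(\theta)$ be its average over the circle of points of norm $|\xi|/2$ at angle $\theta$ from $\xi$. For $1<\nu\le2$, denote by $[F]_\nu$ the $(\nu-1)$-Hölder seminorm of $\nabla F$ on the ball of radius $|\xi|/2$.

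Differentiate in $\theta$ and compare $\nabla F$ with its value at $\xi/2$. The azimuthal contribution of that value averages to zero, and $\nabla F(0)=0$. Hence
$$|\bar F'(\theta)|\le C[F]_\nu\,|\xi|^\nu\theta^{\nu-1}.\tag{3.1}$$

From now on fix $\nu\in(\max(1,2s),2)$.

**Lemma 3.1.** *There is $c=c(p)>0$ such that, for $g=g(v)$ supported in $\{|v|\le5V\}$,*
$$\|Q_R(g,g)\|_\infty+R^{c}\,\|Q_R(g,g)-Q(g,g)\|_\infty\le L^C\|g\|_\infty\|g\|_{C^\nu}.$$

*Proof.* Apply (3.1) to $F(y)=g(\bar v+y)g(\bar v-y)$, where $\bar v=(v+v_*)/2$. By interpolation, $[F]_\nu\le C\|g\|_\infty\|g\|_{C^\nu}$.

Choose a small $\eta>0$ with $\nu-\eta>2s$. Lemma 2.2 gives
$$|\bar F(\theta_R)-\bar F(0)|\le C[F]_\nu|\xi|^\nu\bar\theta^\nu,\qquad|\bar F(\theta_R)-\bar F(\theta)|\le C[F]_\nu|\xi|^{\nu-2\eta}\bar\theta^{\nu-\eta}R^{-p\eta}.$$
We have $\int|\xi|\bar\theta^{\nu-\eta}db=C|\xi|^\gamma$, and only $|\xi|\le CV$ contributes to the integral in $v_*$. ∎

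### 3.2. A weighted bound

Symmetrizing $\mathsf b$ so that it is supported in $\theta\le\pi/2$ does not change $Q(g,g)$. With this kernel, set
$$Q(g,\phi)=\iint|\xi|^\gamma\,\mathsf b\,(g_*'\phi'-g_*\phi)\,d\sigma\,dv_*.$$
The following lemma is proved in Appendix B.

**Lemma 3.2.** *Let $2s<\nu'\le2$ and $|g|,|\phi|\le\rho$. Suppose that $|\phi(v+\zeta)+\phi(v-\zeta)-2\phi(v)|\le\rho(v)|\zeta|^{\nu'}$ for $|\zeta|\le1$. Then $|Q(g,\phi)|\le C\langle v\rangle^{\gamma+\nu'}\rho$.*

Taking $\nu'=\min(2,4s)$, we obtain
$$|Q(g,\rho)|+|Q(g,f_t)|\le C\langle v\rangle\rho\,\|g/\rho\|_\infty.\tag{3.2}$$

### 3.3. Approximate solutions stay close to $f$

Given probability measures $\mu_{t_k}$, define
$$u_t=P_{t-t_k}\mu_{t_k}\qquad\text{for }\bar t_k\le t<\bar t_{k+1}.$$
Consider the conditions
$$|u_{\bar t_0}-f_{\bar t_0}|\le h\rho,\tag{$E_0$}$$
$$\Big|u_{\bar t_{k}}-P_hu_{\bar t_{k-1}}-\int_{\bar t_{k-1}}^{t_{k}}P_{\bar t_{k}-r}\,Q_R(u_r,u_r)\,dr\Big|\le\tau^{-4}h^2\rho\qquad(k\ge1).\tag{$E_k$}$$

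**Proposition 3.3.** *Let $a_0=a_0(p,\delta)$ be small enough, and let $\bar t_{n+1}\le T_*$. Suppose that for all $k\le n$ the measure $\mu_{t_k}$ is supported in $\{|v|\le V\}$ and $(E_k)$ holds. Then, for small $\varepsilon$,*
$$|u_t-f_t|\le C\kappa\rho\qquad\text{on }[\bar t_0,\bar t_{n+1}).$$

*Proof.* We have $|P_rf_t-f_{t+r}|\le Cr\rho$, so it suffices to prove $|u_{\bar t_n}-f_{\bar t_n}|\le\kappa\rho$. We argue by induction on $n$. In particular we may assume $u\le C\rho$ on $[\bar t_0,\bar t_n)$.

*Step 1: an exact mild solution.* Set
$$\tilde u_t=P_{t-\bar t_0}f_{\bar t_0}+\int_{\bar t_0}^tP_{t-r}Q_R(u_r,u_r)\,dr,\qquad e=u-\tilde u .$$
The kernel $G$ is Gaussian and collisions conserve energy. Hence $u$, $Q_R(u,u)$, $\tilde u$, $f$ and their derivatives in $(x,v)$ up to order two are at most $\varepsilon^{10}e^{-|v|}$ on $\{|v|\ge4V\}$. In the estimates below we may therefore cut them off at $|v|=5V$, and the weight $\rho$ costs only a power of $L$.

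On such functions, $Q_R$ is a bilinear map on $L^\infty$ of norm at most $R^2L^C\le\tau^{-1}$. Sum the conditions $(E_k)$. The time intervals that they omit have total length $O(h)$. We find
$$|e|\le C\tau^{-4}h\rho=C\tau^{26}\rho\qquad\text{on }[\bar t_0,\bar t_n].$$

*Step 2: regularity in $v$.* Let $\mathcal N=\sup_{t,x}\|\tilde u_t(x,\cdot)\|_{C^\nu}$, which is finite. Step 1 and Lemma 3.1 give $\|Q_R(u,u)\|_\infty\le L^C\mathcal N+1$.

Apply Duhamel's formula over the last $t'$ units of time, or from $\bar t_0$ if less time has elapsed. By (1.6),
$$\mathcal N\le C(\kappa^2t')^{-\nu/2}+C\kappa^{-\nu}(t')^{1-\nu/2}(L^C\mathcal N+1).$$
Choosing $t'=\kappa^{4/(2-\nu)}$ gives $\mathcal N\le\kappa^{-C_1}$, with $C_1$ depending only on $\nu$.

By Lemmas 3.1 and 3.2, on $\{|v|\le4V\}$,
$$|Q_R(u,u)-Q(u,\tilde u)|\le L^C\kappa^{-C_1}(\tau^{25}+R^{-c})\,\rho.$$
We choose $a_0$ so that this is at most $\kappa^2\rho$.

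*Step 3: maximum principle.* On $\{|v|\le4V\}$, the difference $d=\tilde u-f$ satisfies
$$(\partial_t+v\cdot\nabla_x-\kappa^2\Delta_v)d=Q(u,d)+Q(d,f)+O(\kappa^2\rho).$$
We claim that $|d|<\lambda(t)\rho$, where $\lambda(t)=\kappa^2e^{C_2Vt}$ and $C_2$ is large. This holds initially and on $\{|v|\ge4V\}$.

At a first contact point, suppose that $d=\lambda\rho$; the other sign is treated in the same way. There $\nabla_xd=0$, $\Delta_vd\le C\lambda\rho$, and the left time derivative of $d$ is at least $\dot\lambda\rho$. Since $u\ge0$ and $d-\lambda\rho$ attains its maximum $0$ at this point, we also have $Q(u,d)\le\lambda Q(u,\rho)$. Then (3.2) gives $\dot\lambda\le CV\lambda$, which is false for large $C_2$.

Finally, $\lambda\le\kappa^2\varepsilon^{-o(1)}$ because $V=o(L)$. Hence $|u-f|\le|d|+|e|\le\kappa\rho$. ∎

## 4. Propagating chaos

### 4.1. The good event

Let $\mathcal F_t$ be the natural filtration, and build $u$ from the empirical measures as in Section 3.3. Put $v_{ij}=v_i-v_j$, $B_{ij}=B_i-B_j$ and $\mathrm{cl}(t)=\max(-1,\min(1,t))$. A superscript $1$ denotes the first coordinate. We consider the martingales
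$$B_i,\quad\int1_{|v_i|\le L}\,v_i\cdot dB_i,\quad\int\frac{x_{ij}}{|x_{ij}|}\cdot dB_{ij},\quad\int\mathrm{cl}\Big(\frac{v^1_{ij}}{\tau^{4/3}}\Big)dB^1_{ij},\quad\int\mathrm{cl}\Big(\frac{x^1_{ij}}{3L\tau^4}\Big)dB^1_{ij}.$$

Fix $k_0=\lceil10/\alpha\rceil$. The conditions at step $n$ are the following.

* **(G1)** Each of these martingales oscillates by at most $1$ on $[(t_n-\tau)_+,t_n]$.
* **(G2)** For every $t_l\in[t_n-\tau,t_n]$, the clusters of $[t_l,t_n]$ have at most $k_0$ elements.
* **(G3)** All speeds are at most $L$ on $[0,t_n]$, and at most $V$ at time $t_n$.
* **(G4)** Condition $(E_n)$ holds.

Let $\mathcal G_n\in\mathcal F_{t_n}$ be the event that these hold at all steps up to $n$. Let $\mathcal G'_{n+1}$ be the event that $\mathcal G_n$ holds and (G1), (G2) hold at step $n+1$. By Proposition 3.3,
$$|u_t-f_t|\le C\kappa\rho\qquad\text{on }\mathcal G_n,\ \text{ for }\bar t_0\le t<\bar t_{n+1}.\tag{4.1}$$
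The probability that (G1) fails is very small, by the exponential martingale inequality.

To control large velocities we use the weight
$$\Psi(v)=W(|v|^2),\qquad W(E)=(1+\beta E/m)^m,\qquad m=\lfloor L/\sqrt{\log L}\rfloor.$$
It satisfies
$$W(E)\le e^{\beta E},\quad W(CE+C)\le\varepsilon^{-o(1)}W(E),\quad W(V^2)\ge\varepsilon^{-10},\quad|\nabla^2\Psi|\le Cm\Psi.\tag{4.2}$$
We set $\mathcal W_n=\max\big(1,\max_{l\le n}\mathbb E[1_{\mathcal G_l}\mu_{t_l}(\Psi)]\big)$.

### 4.2. Periods of free flight

For $t_n\ge\tau$, cut $[t_n-\tau,t_n]$ into $\tau^{-3}$ *slots* of length $\tau^4$. Their endpoints belong to the grid $(t_l)$.

**Lemma 4.1.** *Fix $k$ and let $\varepsilon$ be small. On $\mathcal G_n$, if $t_n\ge\tau$, any $k$ particles have a common slot during which none of them meets any particle. For all $n$, their energy at time $t_n$ is at most $CV^2$.*

*Proof.* Let $S$ be a cluster of $[t_n-\tau,t_n]$. Its diameter is $O(L\tau)$, so it lifts to $\mathbb R^3$. Write $\hat x=x/|x|$ and consider
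$$\mathcal M=\sum_{i<j\in S}\hat x_{ij}\cdot v_{ij},\qquad|\mathcal M|\le CL.$$
Free transport increases $\mathcal M$. The repulsive force $F_{ij}=|F_{ij}|\hat x_{ij}$ contributes
$$2|F_{ij}|+|F_{ij}|\sum_{l\ne i,j}\hat x_{ij}\cdot(\hat x_{il}-\hat x_{jl})\ge2|F_{ij}|,$$
because the gradient of the norm is a monotone map. With (G1), the total impulse $\sum_{i<j\in S}\int|F_{ij}|\,dt$ is therefore at most $CL$.

Put $\varrho=\tau^{4/3}$ and $\eta=3L\tau^4$, and fix $i,j\in S$. Apply the Itô–Tanaka formula to a primitive of $\mathrm{cl}(\cdot/\varrho)$ evaluated at $v_{ij}^1$. Apply the product rule to $\mathrm{cl}(x^1_{ij}/\eta)\,v^1_{ij}$. The impulse bound and (G1) give, respectively,
$$\frac{\kappa^2}\varrho\int1_{|v^1_{ij}|<\varrho}\,dt\le CL,\qquad\frac1\eta\int1_{|x^1_{ij}|<\eta}\,|v^1_{ij}|^2\,dt\le CL.$$
So the time spent with $|x_{ij}|<\eta$ is at most $CL(\varrho\kappa^{-2}+\eta\varrho^{-2})\le CL^2\tau^{13/12}$.

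If $i$ and $j$ meet during a slot, then $|x_{ij}|<\eta$ throughout that slot. They therefore meet in at most a fraction $CL^2\tau^{1/12}$ of the slots. Each particle has fewer than $k_0$ possible partners, and the first claim follows.

Apply this claim to the union of the clusters of the $k$ particles. At the start of the common slot, this union has no potential energy and its speeds are at most $V$. Then (2.1) and (G1) give the energy bound. If $t_n<\tau$, start from time $0$ and use (1.4). ∎

### 4.3. Renewal of the correlation bounds

The next proposition is the central estimate. Sums over $\mathbf i$ run over $k$-tuples of distinct labels.

**Proposition 4.2.** *For fixed $k$, all $n$ and all $\Gamma\ge0$,*
$$\mathbb E\Big[1_{\mathcal G_n}\sum_{\mathbf i}\Gamma(z_{\mathbf i}(t_n))\Big]\le C\tau^{-3}N^k\int_{|v_i|\le L}\Gamma,\tag{4.3}$$
$$\mathbb E\Big[1_{\mathcal G_n}\sum_{\mathbf i}W(H_{\mathbf i}(t_n))\,\Gamma(z_{\mathbf i}(t_n))\Big]\le\tau^{-28}\,\mathcal W_n\,N^k\int_{|v_i|\le L}\Gamma.\tag{4.4}$$

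*Proof.* Suppose $t_n\ge\tau$. By Lemma 4.1, there is a slot $[t_l,t']$ during which all members of the clusters of $\mathbf i$ move freely. Let $S$ be the set of particles connected to $\mathbf i$ by real meetings during $[t',t_n]$. Then $|S|=k+q\le kk_0$. The set $S$ moves freely on $[t_l,t']$ and is isolated on $[t',t_n]$.

We sum over the $\tau^{-3}$ slots, over $q$ and over the labels of $S$, and replace $\mathcal G_n$ by the larger event $\mathcal G_l$. Each term is bounded by a functional of $z_S(t_l)$ and of the Brownian increments of $S$. This functional is computed with free motion on $[t_l,t']$ and with the isolated dynamics afterwards.

Given $\mathcal F_{t_l}$, the free states at time $t'$ are independent. By (4.1), their densities satisfy
$$\sum_jG_{\tau^4}(\cdot\,|\,z_j(t_l))=NP_{\tau^4-h^2}\,u_{\bar t_l}\le CN.$$
The sum over labels is therefore dominated by $(CN)^{k+q}$ times Lebesgue measure at time $t'$. Lemma 2.1(ii) bounds the result by
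$$CN^k(N\Lambda_\tau)^q\int_{|v_i|\le L}\Gamma.$$
Since $N\Lambda_\tau\le2R^2L^4\tau\le1$, we obtain (4.3).

For (4.4), note that (2.1), (G1) and (4.2) give
$$W(H_{\mathbf i}(t_n))\le\varepsilon^{-o(1)}\sum_{j\in S}\Psi(v_j(t_l)).$$
For the label carrying the weight, use instead
$$\sum_j\Psi(v_j(t_l))\,G_{\tau^4}(\cdot\,|\,z_j(t_l))\le CN\kappa^{-6}\tau^{-24}\mu_{t_l}(\Psi).$$
By (1.5), the total loss is at most $\tau^{-28}\mathcal W_n$.

If $t_n<\tau$, take $t'=0$ and use (1.4), together with the boundedness of $f_0$ and $\Psi f_0$. ∎

### 4.4. Clusters remain small

**Lemma 4.3.** *We have $\mathbb P(\mathcal G_n\setminus\mathcal G'_{n+1})\le\varepsilon$. On $\mathcal G'_{n+1}$, all speeds are at most $L$ during $[t_n,t_{n+1}]$.*

*Proof.* Assume $\mathcal G_n$, and (G1) at step $n+1$. Suppose that a cluster of $[t_l,t_{n+1}]$ has more than $k_0$ elements. We may take $l\le n$.

The groups already connected at time $t_l$ have at most $k_0$ elements. Add the later links in chronological order, and stop when a group first exceeds $k_0$ elements. We obtain a connected set $S$ with $k_0<|S|\le2k_0$, which has been isolated until that time. By Lemma 4.1 and (2.1), its speeds have stayed below $CV\le L$.

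By (4.3) at time $t_l$ and Lemma 2.1(i), this event has probability at most
$$C\tau^{-3}NL^3(N\Lambda_\tau)^{k_0}.$$
Here $N\Lambda_\tau\le\tau^{1/2}$ and $\tau^{k_0/2}\le\varepsilon^5$, so we may sum over $l$. The last claim follows from the same energy bound. ∎

### 4.5. One time step

Work on $\mathcal G_n$, put $t=t_n$, and let $\mathbb E_n$ denote expectation given $\mathcal F_t$. Free paths and clusters now refer to $[t,t+h]$, and $\phi\ge0$ is a test function.

For each pair $i<j$, let $(z_i^{ij},z_j^{ij})$ move freely until time $t+h^2$, and as an isolated pair afterwards. Define, at time $t+h$,
$$\Delta_{ij}=\phi(z_i^{ij})+\phi(z_j^{ij})-\phi(\tilde z_i)-\phi(\tilde z_j).$$
We set $\Delta_{ij}=0$ instead if the free paths meet at time $t+h^2$.

A cluster is *bad* if it has at least three elements, or if it is a pair that meets during $[t,t+h^2]$. The other clusters are described exactly by the free paths and the $\Delta_{ij}$. Therefore
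$$|\mu_{t+h}(\phi)-Y|\le X,\qquad Y=\frac1N\sum_i\phi(\tilde z_i)+\frac1N\sum_{i<j}\Delta_{ij},\qquad X=\frac1N\sum_{S\text{ bad}}\Theta_S,\tag{4.5}$$
where, again at time $t+h$,
$$\Theta_S=\sum_{i\in S}\big(\phi(z_i)+\phi(\tilde z_i)\big)+\sum_{i<j\in S}|\Delta_{ij}|.$$

Let $D_i$ be the number of $j\neq i$ whose free path meets that of $i$ during $[t+h^2,t+h]$. Given $\mathcal F_t$ and $B_i$, these meetings are independent. By (2.2) and (4.1),
$$\mathbb E_n[D_i\,|\,B_i]\le CLR^2h,\qquad\mathbb E_n[D_i(D_i-1)\,|\,B_i]\le(CLR^2h)^2\le h.\tag{4.6}$$

**Lemma 4.4.** *For bounded Lipschitz $\phi$, the conditional variance of $Y$ is at most $C\|\phi\|_\infty^2/N$, and*
$$\mathbb E_nY=\mu_t(P_h^*\phi)+\int_{t+h^2}^{t+h}\big\langle Q_R(u_r,u_r),P^*_{t+h-r}\phi\big\rangle\,dr+O(\mathfrak n\|\phi\|_{\rm Lip}).$$

*Proof.* Terms involving disjoint labels are conditionally independent, so the variance bound follows from (4.6).

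For the mean, apply Proposition 2.4 on $[t+h^2,t+h]$ to each pair, with $g_i=G_{h^2}(\cdot\,|\,z_i(t))$. Since $N\varepsilon^2=1$, the sum over pairs is the weak form of $Q_R(u,u)$ with the diagonal terms $i=j$ omitted. These terms contribute $N^{-1}h^{-O(1)}\|\phi\|_\infty$. ∎

**Lemma 4.5.** *If $\|\phi\|_{L^1}\le1$ and $\|\phi\|_{\rm Lip}\le h^{-O(1)}$, then*
$$\mathbb P\big(\mathcal G'_{n+1}\cap\{X>\tau^{-2}h^2\}\big)\le\varepsilon.$$

*Proof.* *Step 1.* Consider an isolated system $S$ of $k\le k_0$ particles. Let $\mathcal B$ be the event that it forms a bad cluster with all speeds at most $L$. We claim that
$$\int\mathbb E[1_{\mathcal B}\,\Theta_S]\,dz_S(t)\le\varepsilon^{2(k-1)}\tau^{-1}h^2.\tag{4.7}$$

We use Proposition 2.4 with $g_1,g_2$ equal to smooth velocity cutoffs, or to their images under $P_{h^2}$. The pre/post-collisional change of variables and $\|\phi_r\|_{L^1}\le1$ show the following: a pair colliding during $J$ contributes at most $C\varepsilon^2(R^2L^4|J|+\mathfrak n)$.

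If $k=2$, take $|J|=2h^2$. This bounds the terms $\phi(z_i)$ and $\phi(\tilde z_i)$. The term $\Delta_{ij}$ can be nonzero on $\mathcal B$ only if the free paths meet both before and after $t+h^2$. By Proposition 2.4, this event has measure $O(\varepsilon^2\mathfrak n)$.

If $k\ge3$, we treat the three kinds of terms separately.

* For $\phi(\tilde z_i)$, apply Lemma 2.1(i) with $S_0=\{i\}$.
* For $|\Delta_{ij}|$, apply it with $S_0=\{i,j\}$, and then use the pair bound with $|J|\le h$.
* For $\phi(z_i)$, sum over the possible sets $S'$ of particles connected to $i$ by real meetings. The set $S'$ is isolated. Apply Lemma 2.1(i) with $S_0=S'$, and then Lemma 2.1(ii) within $S'$, with $S_0=\{i\}$.

Each case gives at most $C(\varepsilon^2R^2L^4h)^{k-1}$. By (1.5), this proves (4.7).

*Step 2.* On $\mathcal G'_{n+1}$, each term $\Theta_S/N$ is at most $\bar x=C\|\phi\|_\infty/N$. For any fixed integer $M$,
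$$(X-M\bar x)_+^M\le N^{-M}\sum_{S_1,\dots,S_M\text{ distinct and bad}}\ \prod_l\Theta_{S_l}.$$
Distinct clusters are disjoint and isolated. Bound each factor by $1_{\mathcal B}\Theta_{S_l}$, computed with the isolated dynamics of $S_l$. These variables are independent given $\mathcal F_t$. Then (4.3) and (4.7) yield
$$\mathbb E\big[1_{\mathcal G'_{n+1}}(X-M\bar x)_+^M\big]\le C_M\,\tau^{-3}(\tau^{-1}h^2)^M.$$
Markov's inequality concludes, for $M$ large in terms of $\alpha$. ∎

### 4.6. Large velocities

**Lemma 4.6.** *On $\mathcal G'_{n+1}$, condition (G3) fails at step $n+1$ with probability at most $\varepsilon$.*

*Proof.* We use (4.5) with $\phi=\Psi$. Very small events remain harmless, since the relevant second moments of $\Psi$ are at most $e^{CL^2}$.

By (4.2), $P_h^*\Psi\le e^{C\kappa^2mh}\Psi$, and $\Psi_r=P^*_{t+h-r}\Psi$ satisfies $|\nabla^2\Psi_r|\le Cm\Psi$.

For the pair $(i,j)$, energy conservation allows us to replace $\Psi$ by its minimum with $W(|v_i(t)|^2+|v_j(t)|^2+2)$. This function has Lipschitz norm at most $\varepsilon^{-o(1)}(\Psi(v_i(t))+\Psi(v_j(t)))$. The errors from Proposition 2.4 therefore add up to $\mathfrak n\,\mu_t(\Psi)$.

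For the main term, apply (3.1) with exponent $2$ to $F(y)=\Psi_r(\bar v+y)+\Psi_r(\bar v-y)$, where $\bar v=(v+v_*)/2$. With Lemma 2.2, this gives
$$\begin{aligned}\Big|\int(\Psi_r'+\Psi_{r*}'-\Psi_r-\Psi_{r*})\,|\xi|\,db\Big|&\le CW(|v|^2+|v_*|^2)\int\min(1,m|\xi|^2\bar\theta^2)\,|\xi|\,db\\&\le Cm^s|\xi|^{1-2s}\,W(|v|^2+|v_*|^2).\end{aligned}$$
By symmetry we may assume $|v_*|\le|v|$. Then $W(|v|^2+|v_*|^2)\le\Psi(v)\min(e^{\beta|v_*|^2},2^m)$. Since $2^m\kappa\to0$, (4.1) gives, for $|v|\le2V$,
$$\int u_r(x,v_*)\min(e^{\beta|v_*|^2},2^m)\,|\xi|^{1-2s}\,dv_*\le C(1+V^{1-2s}).$$
Larger velocities make a very small contribution. Since $m^s(1+V^{1-2s})=o(L)$, we obtain
$$\mathbb E_nY\le(1+o(L)h)\,\mu_t(\Psi).$$

The negative part of $Y$ is at most $\frac1N\sum_i\Psi(\tilde v_i)(D_i-1)_+$. By (4.6), its conditional mean is at most $Ch\,\mu_t(\Psi)$.

On $\mathcal G'_{n+1}$ we have $\Theta_S\le CW(H_S(t))$. By Lemma 2.1(i), bad configurations of $k$ particles have measure at most $\varepsilon^{2(k-1)}\tau^{-1}h^2$. Hence (4.4) gives
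$$\mathbb E[1_{\mathcal G'_{n+1}}X]\le C\tau^{-29}h^2\,\mathcal W_n\le h\,\mathcal W_n.$$

Altogether,
$$\mathbb E[1_{\mathcal G'_{n+1}}\mu_{t_{n+1}}(\Psi)]\le(1+o(L)h)\,\mathcal W_n,$$
uniformly in $n$. Since $\mathcal W_0\le C$, iteration bounds the left side by $\varepsilon^{-o(1)}$. A particle of speed greater than $V$ contributes at least $\varepsilon^{-10}/N$ to $\mu_{t_{n+1}}(\Psi)$, so Markov's inequality concludes. ∎

### 4.7. End of the proofs

*Proof of Theorem 1.1.* *Step 1: the good event has high probability.* At time $0$, assumption (1.4) gives (G2) and (G3) with probability at least $1-\varepsilon$.

It also gives $\|F_0^{N:2}-f_0^{\otimes2}\|_{L^1}\le C\varepsilon$. Apply Chebyshev's inequality to $\phi=G_{h^2}(z|\cdot)$, with $z$ in a net of $\{|v|\le4V\}$ of cardinality $h^{-O(1)}$. This gives $(E_0)$ outside an event of probability $\varepsilon h^{-O(1)}$.

Now assume $\mathcal G_n$. Lemmas 4.3 and 4.6 give (G1)–(G3) at step $n+1$, except with probability $2\varepsilon$. For (G4), take again $\phi=G_{h^2}(z|\cdot)$. Then $\|\phi\|_{L^1}=1$ and $\mu_{t_{n+1}}(\phi)=u_{\bar t_{n+1}}(z)$. By (4.5), Lemma 4.4 with Chebyshev's inequality, and Lemma 4.5, the left side of $(E_{n+1})$ at $z$ is at most $C\tau^{-2}h^2$, except with probability $2\varepsilon$.

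All terms in $(E_{n+1})$ are $h^{-O(1)}$-Lipschitz in $z$, and they are at most $\varepsilon^{10}e^{-|v|}$ for $|v|\ge4V$. A union bound over the net therefore gives $(E_{n+1})$. Summing over the steps,
$$\mathbb P(\mathcal G_n^c)\le\varepsilon h^{-O(1)}\le\kappa\qquad\text{for }t_n\le T+3h.$$

*Step 2: marginals.* Fix $t\le T$. Choose $n$ with $t\in[\bar t_n,\bar t_{n+1})$, or $n=0$ if $t<h^2$.

By (4.3), Lemma 2.1(i) and exchangeability, the probability that $\mathcal G_{n+2}$ holds and that particle $1$ has a link during $[t_n,t_{n+2}]$ is at most $C\tau^{-3}R^2L^7h\le\tau$. Hence, except with probability $C_j\kappa$, the first $j$ particles coincide at time $t$ with their free paths started at $t_n$.

If $t\ge h^2$, exchangeability shows that the law of these free states is within $j^2/N$ of $\mathbb E[u_t^{\otimes j}]$ in total variation. We conclude with (4.1). If $t<h^2$, we conclude directly from (1.4). ∎

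*Proof of Theorem 1.2.* Take $\delta=6/p\le\delta_0$. Including the periodic images, the screened and unscreened pair forces differ by at most $C\varepsilon^{-1}R^{-p-1}\le C\varepsilon^5$. The drifts of each particle thus differ by at most $C\varepsilon^3$.

By Girsanov's theorem, the relative entropy between the two $N$-particle path laws is at most $CN\varepsilon^6\kappa^{-2}\le C\varepsilon^3$. Pinsker's inequality and Theorem 1.1 finish the proof. ∎

## Appendix A. Sensitivity of the scattering

*Proof of Lemma 2.3.* Let $\omega(r)=r^{-1-p/2}(1-r/R)_+$, a nonincreasing function. The choice of $\chi$ gives
$$|\nabla^2\Phi_R|\le C\omega^2,\qquad\omega\le C\big|(\sqrt{\Phi_R})'\big|.$$
Conservation of energy and angular momentum shows that $r=|Y|$ satisfies $\dot r^2\ge4(\Phi_R(r_0)-\Phi_R(r))$. Taking $\psi=\sqrt{\Phi_R(r)}$ as the variable of integration, with $\psi_0=\sqrt{\Phi_R(r_0)}$, we find
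$$\int\omega(|Y|)\,dt\le C\int_0^{\psi_0}\frac{d\psi}{\sqrt{\psi_0^2-\psi^2}}\le C.$$

By (2.3), $Y$ spends a time at most $T_1=\varepsilon^{-1/80}$ in $\{|y|\le2R\}$. Also $r_0\ge cL^{-2/p}$, so $\omega(|Y|)$ and the third derivatives of $\Phi_R$ near $Y$ are at most $L^C$. As long as $|y-Y|\le\varepsilon^{1/20}$, we therefore have
$$|\ddot e|\le\bar\omega^2(|e|+\varepsilon^{1/10}),\qquad\text{where }\bar\omega=C\omega(|Y|)+T_1^{-1}.$$

The quantity $\mathcal E=|e|+\varepsilon^{1/10}+|\dot e|/\bar\omega$ satisfies
$$\dot{\mathcal E}\le\big(\bar\omega+(-\dot{\bar\omega}/\bar\omega)_+\big)\,\mathcal E.$$
The function $\bar\omega$ first increases and then decreases, and $\int\bar\omega\,dt\le C$. Hence
$$\mathcal E\le C\varepsilon^{1/10}\,\frac{\max\bar\omega}{\min\bar\omega}\le L^C\varepsilon^{1/10-1/80}.$$
This is much smaller than $\varepsilon^{1/20}/\max(1,\bar\omega)$, and a continuity argument concludes. ∎

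## Appendix B. The weighted bound on the collision operator

*Proof of Lemma 3.2.* Fix $v$ and $\theta$. The vectors $v'-v$ and $v_*'-v$ are orthogonal, with lengths $|\xi|\sin\frac\theta2$ and $|\xi|\cos\frac\theta2$. By rotational invariance, after averaging over the azimuth, the changes of variables $v_*\mapsto v'$ and $v_*\mapsto v_*'$ produce the factors $\sin^{-3}\frac\theta2$ and $\cos^{-3}\frac\theta2$. Thus, as in [1],
$$Q(g,\phi)=\iint|\xi|^\gamma\,\mathsf b\,g_*'\,(\phi'-\phi)\,d\sigma\,dv_*+\phi\,\big(g*|\cdot|^\gamma\big)\int\mathsf b\,\big(\cos^{-3-\gamma}\tfrac\theta2-1\big)\,d\sigma.$$
The last term is at most $C\langle v\rangle^\gamma\rho$.

In the first term, given $v_*'$ and $\theta$, the increment $\zeta=v'-v$ is uniformly distributed on a centred circle of radius $|v_*'-v|\tan\frac\theta2$. For $|\zeta|\le1$ we use the second difference of $\phi$. For $|\zeta|>1$ we have $|\phi'-\phi|\le C\rho(v)|\zeta|^{\nu'}$, unless $|v|\ge1$ and $|v'|<|v|/4$. These cases contribute at most
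$$C\rho(v)\int\rho(v_*')\,|v-v_*'|^{\gamma+\nu'}dv_*'\int\theta^{\nu'}\mathsf b\,d\sigma\le C\langle v\rangle^{\gamma+\nu'}\rho(v).$$

In the remaining case, energy conservation gives $|v_*'|\ge c|v|$. Also $|v_*'-v|\ge\frac34|v|\cot\frac\theta2$. Together these imply $|v_*'|\ge c|v|/\theta$, and so $|g_*'|\le C\rho(v)\theta^7$. Using $|\phi'-\phi|\le2\rho(v')$ and changing variables to $v'$, we bound this part by
$$C\rho(v)\,|v|^\gamma\int\rho(v')\,dv'\int\theta^{4-\gamma}\,\mathsf b\,d\sigma\le C\langle v\rangle^\gamma\rho(v).\qquad∎$$
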